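\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Sph}{{\mathbb S}^2}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}

\begin{document}

\title[]{Laplace eigenvalues of high index --- rotationally symmetric extremizers on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Among simply connected spherical domains of area $2\pi$, the hemisphere is shown to minimize the $n$th Dirichlet eigenvalue and to maximize the $n$th positive Neumann eigenvalue, whenever $n$ is one of the triangular numbers $1,3,6,10,\dots$. No other smooth domain is extremal. More generally, both of P\'olya's inequalities hold on simply connected spherical domains of any area, at every energy $l(l+1)$. Corresponding bounds are obtained at the Landau levels of a constant magnetic field, and for Robin boundary conditions. The proof rests on a quadratic identity for a finite ladder of derivatives and an index count for the Cauchy--Riemann operator.

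The hemisphere is conjectured to be extremal for the associated eigenvalue sums as well.
\end{abstract}

\maketitle

\section{\bf Introduction}

An eigenvalue inequality can be sharp in two ways. It is \emph{asymptotically} sharp if it agrees with the Weyl law as the index tends to infinity, and \emph{geometrically} sharp if some domain attains it at a fixed index. Laugesen and Siudeja \cite{LS11} stressed this distinction, and found geometrically sharp bounds of arbitrarily high index with rotationally symmetric extremizers. To do so they summed the eigenvalues, corrected the area by the moment of inertia, and restricted the competitors to linear images of one domain.

We will show that on the sphere, for infinitely many indices, none of these concessions is needed. Write $\lambda_1,\lambda_2,\dots$ for the Dirichlet eigenvalues and $0=\mu_1,\mu_2,\dots$ for the Neumann eigenvalues of a simply connected domain of area $A$ in the unit sphere. We prove for each integer $l\geq 1$ that
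\begin{equation} \label{intro1}
\#\{ j : \lambda_j \leq l(l+1) \} \ \leq \ \frac{l(l+1)A}{4\pi} \ \leq \ \#\{ j : \mu_j < l(l+1) \}
\end{equation}
when the boundary is smooth. The middle quantity is the Weyl term. Equality holds on either side precisely for the hemisphere, and so these bounds are sharp in both senses at once.

Taking $A=2\pi$ solves two infinite families of shape optimization problems. The hemisphere
\[
\text{minimizes } \lambda_1,\lambda_3,\lambda_6,\lambda_{10},\dots \qquad \text{and maximizes } \mu_2,\mu_4,\mu_7,\mu_{11},\dots
\]
among simply connected domains of the same area. The first entries in these lists are the spherical Faber--Krahn and Szeg\H{o}--Weinberger theorems. To our knowledge all the others are new. The statement for $\lambda_3$ is a spherical counterpart of the conjecture that the disk minimizes the third eigenvalue in the plane \cite{He06}.

The method applies also to constant magnetic fields and to Robin conditions, on each surface of constant curvature. See Section~\ref{results}. It does not settle the conjecture in \cite{LS11} about Neumann sums on convex \emph{plane} domains, which we recall in Section~\ref{open}.

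\subsection*{Intuition}
A spherical harmonic of degree $l$ can be differentiated covariantly $l$ times in the $\bar z$ direction, and the next derivative vanishes. Thus the harmonic sits at the foot of a ladder $f=(f_0,f_1,\dots,f_l)$ that satisfies a first order system. Now let $f$ be arbitrary. We will find that
\[
\int_\Omega \big( |\nabla f_0|^2 - l(l+1)|f_0|^2 \big) = (\text{a square}) - (\text{a square}) + (\text{a boundary term}) ,
\]
where the squares measure the failure of the $\bar z$-half and the $z$-half of the system. Making the second square vanish leads to lower bounds on eigenvalues, and making the first vanish leads to upper bounds. In each case one must solve a Cauchy--Riemann system while keeping the boundary term of the correct sign. That problem has a Fredholm index, and the index equals the Weyl term plus a remainder whose sign is favorable.

\subsection*{Related work}
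P\'olya \cite{P61} conjectured that the Weyl term bounds the Dirichlet counting function of a plane domain from above, and the Neumann counting function from below. He and Kellner \cite{K66} proved it for tiling domains, and Filonov, Levitin, Polterovich and Sher \cite{FLPS23} for the disk. On the hemisphere the inequalities can be read off from the explicit spectrum; see B\'erard and Besson \cite{BB80}.

The closest earlier work is the recent proof by Tang and Wang \cite{TW26} of the Dirichlet conjecture for all bounded simply connected plane domains. They announce the Neumann case too. Their inequality is strict, and so it has no extremal domain. The idea of transporting a ladder of derivatives around the boundary, and recovering the area from the monodromy, is theirs. We compare the two arguments in Section~\ref{mainproof}.

Three further ideas are borrowed. The finite ladder on the sphere goes back to Calabi's work on minimal spheres \cite{C67}. Ejiri and Micallef \cite{EM08} bounded the Morse index of a minimal surface by solving a $\bar\partial$-equation and counting the obstructions with Riemann--Roch. Our boundary conditions are of Atiyah--Patodi--Singer type \cite{APS75}, and that index theorem was used to count eigenvalues below the lowest Landau level by Fournais, Frank, Goffeng, Kachmar and Sundqvist \cite{FFGKS}. Their situation corresponds to a ladder with a single rung.

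Laugesen and Siudeja extended their eigenvalue sum bounds to starlike plane domains in \cite{LS14}, using additional geometric factors. Results on low eigenvalues are summarized in Section~\ref{literature}.

\section{\bf Assumptions and notation} \label{notation}

\subsection*{Geometric quantities}
Let $S_K$ be the complete simply connected surface of constant curvature $K$, so that $S_1=\Sph$. Throughout, $\Omega \neq S_K$ is a simply connected domain in $S_K$ with compact closure. Write $A$ for its area and $L$ for its perimeter. We call $\Omega$ \emph{smooth} if it is bounded by a $C^\infty$ Jordan curve.

We identify $\Omega$ with a plane domain carrying the metric $\eta^2|dz|^2$, where
\[
\eta = \frac{2}{1+K|z|^2}, \qquad z=x+iy .
\]
When $K>0$ this means projecting stereographically from a point outside $\Omega$, chosen outside $\overline{\Omega}$ if the domain is smooth or Lipschitz. The form
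\[
\omega = \eta\,(x\,dy-y\,dx)
\]
satisfies $d\omega=\eta^2\,dx\wedge dy$, and so $\int_{\partial \Omega}\omega=A$ when $\Omega$ is smooth. From now on, integrals over $\Omega$ are taken with respect to $dx\,dy$, and norms of differentials are Euclidean.

\subsection*{Eigenvalues}
For a constant magnetic field $B\geq 0$ and Robin parameter $\sigma\in\R$, the Rayleigh quotient is
\[
R[u] = \frac{\int_\Omega |du-iBu\,\omega|^2 + \sigma\int_{\partial\Omega}|u|^2\,ds}{\int_\Omega |u|^2\eta^2} ,
\]
where $ds$ is arclength in $S_K$ and $u$ is complex valued. The min-max principle over $C_c^\infty(\Omega)$ defines the Dirichlet eigenvalues $\lambda_1\leq\lambda_2\leq\dots$. For Lipschitz domains, min-max over $H^1(\Omega)$ defines the Robin eigenvalues $\rho_1\leq\rho_2\leq\dots$, which become the Neumann eigenvalues $\mu_1\leq\mu_2\leq\dots$ when $\sigma=0$. We take $B=0$ unless a field is mentioned.

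The inner product on $\C^r$ is linear in its first slot, and $\dagger$ denotes the adjoint matrix.

\section{\bf Sharp bounds on individual eigenvalues} \label{results}

\subsection*{Dirichlet and Neumann eigenvalues on the sphere}

\begin{theorem} \label{sphere}
If $\Omega\subset\Sph$ is smooth and simply connected, then for each integer $l\geq 1$,
\begin{equation} \label{sphereeq}
\#\{ j : \lambda_j \leq l(l+1) \} \ \leq \ \frac{l(l+1)A}{4\pi} \ \leq \ \#\{ j : \mu_j < l(l+1) \} .
\end{equation}
In each of these inequalities, equality holds if and only if $\Omega$ is a hemisphere.
\end{theorem}

The proof is in Section~\ref{mainproof}. The domain need not be convex or symmetric, and need not lie in a hemisphere.

\begin{corollary} \label{hemisphere}
Let $n=l(l+1)/2$ with $l\geq 1$. Among simply connected domains in $\Sph$ of area $2\pi$, the hemisphere minimizes $\lambda_n$. Among those with Lipschitz boundary, it maximizes $\mu_{n+1}$. That is,
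\[
\mu_{n+1} \leq l(l+1) \leq \lambda_n .
\]
In both problems, every smooth extremizer is a hemisphere.
\end{corollary}

\begin{remarks} \rm \

1. The eigenvalue $l(l+1)$ of the hemisphere is multiple, for the Neumann problem always and for the Dirichlet problem when $l \geq 2$. The corollary concerns the top of the Dirichlet cluster and the bottom of the Neumann cluster. See Appendix~\ref{app}.

\smallskip
2. Theorem~\ref{sphere} gives information at every index and every area. If $l(l+1)$ is the largest level strictly below $4\pi n/A$ then $\lambda_n > l(l+1)$, and if it is the smallest level strictly above $4\pi n/A$ then $\mu_{n+1} < l(l+1)$. Both levels equal $4\pi n/A+O(\sqrt{n})$, in agreement with the Weyl law.
\end{remarks}

\subsection*{Magnetic and Robin eigenvalues}
The inequalities in Theorem~\ref{sphere} are the case $K=1$, $B=\sigma=0$ of the next result. The number $\Lambda$ appearing in it is the $l$th Landau level.

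\begin{theorem} \label{general}
Let $K\in\R$, $B\geq 0$ and $\sigma\in\R$. Let $l\geq 1$ be an integer with $B+lK>0$, and put
\[
\Lambda=(2l+1)B+l(l+1)K .
\]
\begin{enumerate}
\item[(i)] If $\Omega\subset S_K$ is smooth and simply connected, then
\begin{align}
\#\{ j : \lambda_j \leq \Lambda \} & \leq \frac{(\Lambda-B)A}{4\pi} , \label{dir} \\
\#\{ j : \rho_j < \Lambda \} & \geq \frac{(\Lambda+B)A}{4\pi} - \frac{\sigma L}{2\pi} . \label{rob}
\end{align}
\item[(ii)] With no assumption on the boundary, $\lambda_n\geq\Lambda$ whenever $n\geq(\Lambda-B)A/4\pi$. If the boundary is Lipschitz, then $\mu_{n+1}\leq\Lambda$ whenever $0\leq n\leq(\Lambda+B)A/4\pi$.
\end{enumerate}
\end{theorem}

In the plane, \eqref{dir} says that at most $lBA/2\pi$ Dirichlet eigenvalues are less than or equal to $(2l+1)B$. That is the area times the density of the $l$ lower Landau levels. Frank, Loss and Weidl \cite{FLW09} showed that the classical P\'olya bound fails in a magnetic field, and proved this replacement for it on tiling domains. Simple connectivity cannot be dropped from the magnetic bound, as an example in Section~\ref{others} shows.

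\subsection*{Plane domains}
Switching off the field while climbing to higher Landau levels gives:

\begin{corollary} \label{plane}
Let $\Omega$ be a bounded simply connected plane domain, with $B=0$. Then $\lambda_n A\geq 4\pi n$ for $n \geq 1$. If $\Omega$ is smooth, then
\[
\rho_{n+1} A \leq 4\pi n + 2\sigma L
\]
for each $n \geq 0$ and $\sigma \in \R$ for which the right side is nonnegative.
\end{corollary}

The Dirichlet statement is the theorem of Tang and Wang \cite{TW26} without its strictness, and the case $\sigma=0$ is their announced Neumann theorem. For these we claim only a short proof. The endpoint $\sigma=-2\pi n/L$ is the Hersch--Payne--Schiffer bound \cite{HPS74} on the $n$th positive Steklov eigenvalue, and so the Robin inequality interpolates between that bound and P\'olya's.

\section{\bf Open problems} \label{open}

Corollary~\ref{hemisphere} controls one end of each cluster of eigenvalues. It is natural to ask about sums over complete clusters.

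\begin{conjecture} \label{sumconj}
Let $n=l(l+1)/2$. Among simply connected domains in $\Sph$ of area $2\pi$, the hemisphere minimizes $\lambda_1+\dots+\lambda_n$.
\end{conjecture}

The case $l=1$ is the Faber--Krahn theorem. For $l=2$, Corollary~\ref{hemisphere} gives $\lambda_1\geq 2$ and $\lambda_3\geq 6$, whereas the conjecture asks for $\lambda_1+\lambda_2+\lambda_3\geq 14$. One can ask similarly whether the hemisphere maximizes $\mu_1+\dots+\mu_n$.

We do not know whether the inequalities \eqref{sphereeq} survive for domains with holes, or for simply connected surfaces of variable curvature at most $1$.

In the plane, Laugesen and Siudeja \cite[Conjecture~4.2]{LS11} conjecture that the disk maximizes $(\mu_2+\dots+\mu_n)A^3/I$ among convex domains, where $I$ is the moment of inertia. Corollary~\ref{plane} gives $(\mu_2+\dots+\mu_n)A\leq 2\pi n(n-1)$, which is not attained by the disk and so does not suffice.

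\section{\bf Consequences of constant curvature: ladders, and boundary winding} \label{tools}

In this section $\Omega$ is smooth and the hypotheses of Theorem~\ref{general} are in force. Parametrize $\partial\Omega$ counterclockwise by $z(\theta)=F(e^{i\theta})$, where $F$ is a Riemann map from the unit disk. The map $F$ is a diffeomorphism up to the boundary.

For a smooth $2\pi$-periodic function $X(\theta)$ whose values are skew-Hermitian $r\times r$ matrices, define the \emph{boundary form} and the \emph{flux} by
\[
\beta_X(f) = \int_0^{2\pi} \Imag \big\langle f'+Xf , f \big\rangle \, d\theta , \qquad
\Phi(X) = \frac{i}{2\pi}\int_0^{2\pi} \tr X \, d\theta .
\]
The form $\beta_X$ extends continuously to $H^{1/2}(\partial \Omega;\C^r)$, and hence applies to traces of $H^1$ functions.

\subsection*{Ladders}
We begin with a standard Green formula.

\begin{lemma} \label{green}
Let $\cA=\cA_1\,dx+\cA_2\,dy$ be a smooth form on $\overline{\Omega}$ with skew-Hermitian $r \times r$ coefficients, and let $X\,d\theta$ be its restriction to the boundary. Put
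\[
\nabla_1=\partial_x+\cA_1, \quad \nabla_2=\partial_y+\cA_2, \quad P=\nabla_1-i\nabla_2, \quad Q=\nabla_1+i\nabla_2 .
\]
Then the commutator $[P,Q]$ is multiplication by a Hermitian matrix, and
\[
\int_\Omega \big( |Pf|^2-|Qf|^2 \big) = \int_\Omega \big\langle [P,Q]f,f \big\rangle + 2\beta_X(f) , \qquad f \in H^1(\Omega;\C^r) .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{green}]
We have $[P,Q]=2i[\nabla_1,\nabla_2]$, which gives the first claim, and $|Pf|^2-|Qf|^2=4\Imag\langle\nabla_2f,\nabla_1f\rangle$. For smooth $f$,
\[
\partial_x \Imag\langle\nabla_2f,f\rangle - \partial_y \Imag\langle\nabla_1f,f\rangle
= 2\Imag\langle\nabla_2f,\nabla_1f\rangle - \frac12 \big\langle [P,Q]f,f \big\rangle .
\]
Integrate by Stokes' theorem, and then extend to $H^1$ by density.
\end{proof}

Now we choose the form $\cA$. Let
\[
b_j=B+jK \quad (0\leq j\leq l), \qquad c_j=\sqrt{2(b_j+\dots+b_l)} \quad (1\leq j\leq l) ,
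\]
and set $c_0=c_{l+1}=0$. The hypotheses $B \geq 0$ and $B+lK>0$ ensure that $b_1,\dots,b_l$ are positive, and hence so are $c_1,\dots,c_l$. Notice
\begin{equation} \label{sums}
2(b_1+\dots+b_l)=\Lambda-B , \qquad 2(b_0+\dots+b_l)=\Lambda+B .
\end{equation}
For $f=(f_0,\dots,f_l)$ write $(Cf)_j=c_jf_{j-1}$, and define
\[
\cA = -i\diag(b_0,\dots,b_l)\,\omega + \frac{\eta}{2}\big( C\,dz - C^\dagger d\bar z \big) .
\]
Let $X\,d\theta$ be the restriction of $\cA$ to the boundary. The operators in Lemma~\ref{green} become
\begin{equation} \label{PQ}
(Pf)_j = P_jf_j + c_j\eta f_{j-1} , \qquad (Qf)_j = Q_jf_j - c_{j+1}\eta f_{j+1} ,
\end{equation}
where
\[
P_j = 2\partial_z - b_j\eta\bar z , \qquad Q_j = 2\partial_{\bar z} + b_j\eta z .
\]
Define the shifted energy of a scalar function $u$ to be
\[
\cE[u] = \int_\Omega |du-iBu\,\omega|^2 - \Lambda\int_\Omega |u|^2\eta^2 .
\]
Everything in the paper follows from the next identity.

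\begin{lemma}[Ladder identity] \label{ladder}
For all $f\in H^1(\Omega;\C^{l+1})$,
\begin{equation} \label{master}
\cE[f_0] = \int_\Omega |Qf|^2 - \sum_{j=1}^l \int_\Omega |(Pf)_j|^2 + 2\beta_X(f) - \beta_{X_{00}}(f_0) ,
\end{equation}
where $X_{00}$ is the upper left entry of $X$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{ladder}]
Since $2\partial_z\eta=-K\bar z\eta^2$, direct differentiation gives
\[
[P_j,Q_j]=2b_j\eta^2 , \qquad P_j(\eta v)=\eta P_{j+1}v , \qquad Q_j(\eta v)=\eta Q_{j-1}v .
\]
From \eqref{PQ},
\begin{align*}
(PQf)_j & = P_jQ_jf_j - c_{j+1}P_j(\eta f_{j+1}) + c_j\eta Q_{j-1}f_{j-1} - c_j^2\eta^2f_j , \\
(QPf)_j & = Q_jP_jf_j - c_{j+1}\eta P_{j+1}f_{j+1} + c_jQ_j(\eta f_{j-1}) - c_{j+1}^2\eta^2f_j .
\end{align*}
The middle terms cancel when we subtract, leaving
\[
([P,Q]f)_j = \big( 2b_j-c_j^2+c_{j+1}^2 \big)\eta^2 f_j .
\]
The coefficient vanishes for $j\geq 1$, and equals $\Lambda+B$ for $j=0$. Thus Lemma~\ref{green} says
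\begin{equation} \label{greenladder}
\int_\Omega |P_0f_0|^2 + \sum_{j=1}^l \int_\Omega |(Pf)_j|^2 - \int_\Omega |Qf|^2 = (\Lambda+B)\int_\Omega |f_0|^2\eta^2 + 2\beta_X(f) .
\end{equation}
Next apply Lemma~\ref{green} to the scalar form $-iB\omega$, whose operators are $P_0$ and $Q_0$. Because $|P_0u|^2+|Q_0u|^2=2|du-iBu\,\omega|^2$, we find
\[
\int_\Omega |P_0u|^2 = \int_\Omega |du-iBu\,\omega|^2 + B\int_\Omega |u|^2\eta^2 + \beta_{X_{00}}(u) .
\]
Substituting this formula into \eqref{greenladder} proves the lemma.
\end{proof}

\begin{lemma} \label{unique}
Suppose $f\in H^1(\Omega;\C^{l+1})$ and $Qf=0$. If either $f_0\equiv 0$ or $f=0$ on $\partial\Omega$, then $f\equiv 0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{unique}]
The first case follows by induction from $c_{j+1}\eta f_{j+1}=Q_jf_j$. For the second, write $Q_j=2e^{-b_j\psi}\partial_{\bar z}\,e^{b_j\psi}$, where $\psi=K^{-1}\log(1+K|z|^2)$, or $\psi=|z|^2$ if $K=0$. Since $Q_lf_l=0$, the function $e^{b_l\psi}f_l$ is holomorphic. It has zero trace and so vanishes. Then $Q_{l-1}f_{l-1}=0$, and we continue down the ladder.
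\end{proof}

\subsection*{Boundary winding and the index}
A \emph{loop} will mean a smooth $2\pi$-periodic function $\gamma(\theta)$ with values in the invertible $r\times r$ matrices. Write $w(\gamma)$ for the winding number of $\det\gamma$. The next lemma diagonalizes a boundary form.

\begin{lemma} \label{normal}
Let $Y(\theta)$ be smooth, periodic and skew-Hermitian of size $r$, and let $J$ be either $(-1,0]$ or $[0,1)$. Then there exist numbers $\alpha_1,\dots,\alpha_r\in J$ and a loop $\gamma$ such that
\[
\beta_Y(\gamma h) = 2\pi\sum_{k=1}^r\sum_{m\in\Z} (m+\alpha_k)\,|\widehat{h}_k(m)|^2
\]
for all $h\in H^{1/2}$, and
\[
w(\gamma) = \Phi(Y)+\alpha_1+\dots+\alpha_r .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{normal}]
Let $T'+YT=0$ with $T(0)$ the identity, so that $T(\theta)$ is unitary. Diagonalize the monodromy as $T(2\pi)=Ue^{-2\pi i\alpha}U^\dagger$, with $U$ unitary and $\alpha=\diag(\alpha_1,\dots,\alpha_r)$ having entries in $J$. Then $\gamma(\theta)=T(\theta)Ue^{i\alpha\theta}$ is periodic and unitary, and
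\[
(\gamma h)'+Y\gamma h=\gamma\,(h'+i\alpha h) .
\]
Parseval's identity gives the first formula. The second follows from $\det T(\theta)=\exp(-\int_0^\theta\tr Y)$.
\end{proof}

For a loop $\gamma$, let $H^1_-(\gamma)$ consist of those $f\in H^1(\Omega;\C^r)$ whose trace has the form $\gamma h$, with $h$ containing only frequencies $m<0$. Define $H^1_+(\gamma)$ likewise, with frequencies $m>0$. We need the following form of the Riemann--Roch theorem.

\begin{lemma} \label{index}
Let $Z$ be a bounded $r\times r$ matrix function on $\Omega$. Then
\[
2\partial_{\bar z}+Z : H^1_-(\gamma)\to L^2(\Omega;\C^r) \qquad \text{and} \qquad 2\partial_z+Z : H^1_+(\gamma)\to L^2(\Omega;\C^r)
\]
are Fredholm operators, of index $w(\gamma)$ and $-w(\gamma)$ respectively.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{index}]
The second statement is the complex conjugate of the first. Multiplication by $Z$ is compact from $H^1$ to $L^2$, and so we may take $Z=0$. Using the Riemann map, we may suppose $\Omega$ is the unit disk.

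Let $\Pi$ project onto the frequencies $m\geq 0$, and put ${\mathcal H}=\Pi H^{1/2}$. Consider the two surjections
\[
\partial_{\bar z} : H^1\to L^2 \qquad \text{and} \qquad \Gamma : H^1 \to {\mathcal H}, \quad \Gamma f=\Pi(\gamma^{-1}f|_{\partial\Omega}) .
\]
Restricting either one to the kernel of the other gives an operator with the same kernel as the pair $(\partial_{\bar z},\Gamma)$, and with isomorphic cokernel. The kernel of $\Gamma$ is $H^1_-(\gamma)$. The kernel of $\partial_{\bar z}$ is identified with ${\mathcal H}$ by taking traces, and on it $\Gamma$ acts as the Toeplitz operator $\Pi\gamma^{-1}$. This operator is Fredholm with parametrix $\Pi\gamma$, because the commutator of $\Pi$ with a smooth matrix is compact. Its index is unchanged by a homotopy of the loop. Every loop is homotopic to $\diag(e^{iw\theta},1,\dots,1)$ with $w=w(\gamma)$, for which the index is plainly $w$.
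\end{proof}

\section{\bf Proof of Theorems~\ref{sphere} and \ref{general}(i)} \label{mainproof}

\subsection*{The Dirichlet bound}
Let $V$ be the span of the Dirichlet eigenfunctions whose eigenvalues are at most $\Lambda$, so that $\cE[u]\leq 0$ for $u\in V$. Let $Y$ be the $l\times l$ matrix obtained from $X$ by deleting row and column $0$. The diagonal entries of $\cA$ are $-ib_j\omega$, and so by \eqref{sums},
\[
\Phi(Y) = \frac{(b_1+\dots+b_l)A}{2\pi} = \frac{(\Lambda-B)A}{4\pi} .
\]
Apply Lemma~\ref{normal} with $J=(-1,0]$. Then $w(\gamma)\leq\Phi(Y)$. Further, $\beta_Y(v)\geq 0$ for each $v\in H^1_+(\gamma)$, with equality only if $v$ has zero trace.

Writing $f=(u,v)$, define
\[
D : V\oplus H^1_+(\gamma)\to L^2(\Omega;\C^l) , \qquad Df=\big( (Pf)_1,\dots,(Pf)_l \big) .
\]
On the second summand, $D$ has the form $2\partial_z+Z$. Hence $D$ is Fredholm of index $\dim V-w(\gamma)$, by Lemma~\ref{index}.

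Suppose $Df=0$. Since $u$ vanishes on the boundary, the ladder identity \eqref{master} reads
\begin{equation} \label{dirid}
0 \geq \cE[u] = \int_\Omega |Qf|^2 + 2\beta_Y(v) .
\end{equation}
Both terms on the right are nonnegative, and so $Qf=0$ and $f$ has zero trace. Lemma~\ref{unique} shows $f=0$. Thus $D$ is injective and its index is at most $0$. That is,
\begin{equation} \label{dirchain}
\dim V \leq w(\gamma) \leq \Phi(Y) ,
\end{equation}
which proves \eqref{dir}.

\subsection*{The Robin and Neumann bounds}
Let $G=\diag(\sqrt2,1,\dots,1)$. Form a skew-Hermitian matrix $Y$ of size $l+1$ from $X$ by multiplying the $(0,1)$ and $(1,0)$ entries by $\sqrt2$, and adding $i\sigma\,ds/d\theta$ to the $(0,0)$ entry. Comparing terms shows that
\[
2\beta_X(f)-\beta_{X_{00}}(f_0)+\sigma\int_{\partial\Omega}|f_0|^2\,ds = 2\beta_Y(G^{-1}f) ,
\]
and \eqref{sums} gives
\[
\Phi(Y) = \frac{(\Lambda+B)A}{4\pi}-\frac{\sigma L}{2\pi} .
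\]
Apply Lemma~\ref{normal} with $J=[0,1)$. Then $w(G\gamma)=w(\gamma)\geq\Phi(Y)$. Further, $\beta_Y(G^{-1}f)\leq 0$ for each $f\in H^1_-(G\gamma)$, with equality only if $f$ has zero trace.

The kernel $N$ of $Q$ in $H^1_-(G\gamma)$ has dimension at least $w(\gamma)$, by Lemma~\ref{index}. For $f\in N$, the ladder identity reads
\begin{equation} \label{robid}
\cE[f_0]+\sigma\int_{\partial\Omega}|f_0|^2\,ds = -\sum_{j=1}^l\int_\Omega|(Pf)_j|^2 + 2\beta_Y(G^{-1}f) .
\end{equation}
If $f\neq 0$, then Lemma~\ref{unique} shows that $f_0\not\equiv 0$ and that $f$ has nonzero trace. Hence the right side is negative, meaning $R[f_0]<\Lambda$. The functions $f_0$ therefore form a trial space of dimension $\dim N$, and the min-max principle gives
\begin{equation} \label{robchain}
\#\{ j : \rho_j<\Lambda \} \geq w(\gamma) \geq \Phi(Y) .
\end{equation}
This proves \eqref{rob}, and completes the proof of the inequalities in both theorems.

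\subsection*{Equality statement on the sphere}
From now on $K=1$ and $B=\sigma=0$. Equality holds for the hemisphere by Appendix~\ref{app}. Conversely, suppose equality holds on one side of \eqref{sphereeq}. Then equality holds throughout \eqref{dirchain} or \eqref{robchain}, and so every $\alpha_k$ is zero.

\subsubsection*{Step 1: a full set of exact ladders.}
Put $r=l$ in the Dirichlet case and $r=l+1$ in the Neumann case. We claim there is an $r$-dimensional space of functions $f$, smooth on $\overline\Omega$, such that
\begin{enumerate}
\item[(a)] $Qf=0$, and $(Pf)_j=0$ for $j=1,\dots,l$;
\item[(b)] $f_0$ satisfies the Dirichlet or Neumann boundary condition, respectively;
\item[(c)] if $f \neq 0$, then the vector formed by the last $r$ components of $f$ vanishes nowhere on $\partial\Omega$.
\end{enumerate}

In the Dirichlet case, replace $\gamma$ by $e^{-i\theta}\gamma$ in the definition of $D$, which admits the frequency $m=0$. The index of $D$ rises from $0$ to $l$, and so its kernel has dimension at least $l$. For $f=(u,v)$ in this kernel, \eqref{dirid} still holds with nonnegative terms on the right. Hence $Qf=0$ and $\beta_Y(v)=0$, so that the trace of $v$ equals $\gamma$ times a constant vector. That vector is nonzero when $f\neq 0$, by Lemma~\ref{unique}.

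In the Neumann case, replace $\gamma$ by $e^{i\theta}\gamma$ in the definition of $N$, again admitting $m=0$. Then $\dim N\geq\Phi(Y)+l+1$. Require $f_0$ to be orthogonal to the $\Phi(Y)$ eigenfunctions whose eigenvalues lie below $\Lambda$. On the resulting subspace, which has dimension at least $l+1$, we have $\cE[f_0]\geq 0$. But the terms on the right of \eqref{robid} are nonpositive, and so they all vanish. Thus (a) holds, $f_0$ is an eigenfunction with eigenvalue $\Lambda$, and the trace of $f$ is $G\gamma$ times a constant vector. Again (c) follows from Lemma~\ref{unique}.

In both cases $f_0$ is smooth on $\overline\Omega$ by elliptic regularity, and then so is $f$, since $Qf=0$. The claim is proved.

\subsubsection*{Step 2: an ordinary differential equation.}
Let
\[
p = \partial_z\log\eta = -\frac{\bar z}{1+|z|^2} , \qquad \text{so that} \qquad \partial_zp=p^2 , \quad \partial_{\bar z}p=-\frac{\eta^2}{4} .
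\]
Then $P_j=2(\partial_z+jp)$ and $Q_j=2(\partial_{\bar z}-j\bar p)$. By (a), $f_l=\eta^lg$ for a holomorphic function $g$, and $\eta^{-(j-1)}f_{j-1}$ equals $(\partial_z+2jp)(\eta^{-j}f_j)$ times a nonzero constant. Hence $f_0$ is a fixed nonzero multiple of
\begin{equation} \label{bauer}
(\partial_z+2p)(\partial_z+4p)\cdots(\partial_z+2lp)\,g = \sum_{j=0}^l a_j\,p^j g^{(l-j)} .
\end{equation}
(This representation of solutions is classical; see \cite{BR80}.) Using $\partial_zp=p^2$, one finds the $a_j$ are constants, with
\[
a_0=1 , \qquad a_1=l(l+1) , \qquad a_l=(2l)!/l! \, .
\]
The last $r$ components of $f$ are an invertible triangular transform of $g,g',\dots,g^{(r-1)}$. So we have an $r$-dimensional space of holomorphic functions $g$, and by (c) the Wronskian $W$ of a basis has no zeros on $\partial\Omega$.

In the Dirichlet case, (b) says that \eqref{bauer} vanishes on the boundary. In the Neumann case, (b) says $\partial_zf_0=\bar\tau^2\partial_{\bar z}f_0$ on the boundary, where $\tau$ is the Euclidean unit tangent. Let $\dot p=p^2+\bar\tau^2\partial_{\bar z}p$, which is the derivative of $p$ with respect to $z$ along the boundary curve. Then the Neumann condition becomes
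\[
\sum_{j=0}^l a_jp^jg^{(l+1-j)} + (2p^2-\dot p)\sum_{j=1}^l ja_jp^{j-1}g^{(l-j)} = 0 .
\]
In either case, the boundary condition expresses $g^{(r)}+a_1p\,g^{(r-1)}$ in terms of lower derivatives. Therefore $W'=-a_1pW$ on $\partial\Omega$. In other words, the meromorphic function
\[
q = -\frac{W'}{l(l+1)W}
\]
agrees with $p$ on the boundary, and hence $q'=\dot p$ there. A meromorphic function that vanishes on the whole boundary is identically zero. So throughout $\Omega$, each $g$ satisfies
\begin{align}
\sum_{j=0}^l a_jq^jg^{(l-j)} & = 0 && \text{(Dirichlet),} \label{odeD} \\
\sum_{j=0}^l a_jq^jg^{(l+1-j)} + (2q^2-q')\sum_{j=1}^l ja_jq^{j-1}g^{(l-j)} & = 0 && \text{(Neumann).} \label{odeN}
\end{align}

\subsubsection*{Step 3: the residues are half-integers.}
At a zero of $W$ of order $m$, the function $q$ has a simple pole with residue $-t$, where $t=m/l(l+1)$ is positive and rational. Equations \eqref{odeD} and \eqref{odeN} have a regular singular point there. The indicial polynomial is monic of degree $r$, and its constant term is, up to sign,
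\[
a_l\,t^l \quad \text{(Dirichlet)} \qquad \text{or} \qquad l\,a_l\,t^l(2t-1) \quad \text{(Neumann).}
\]
Our space of holomorphic solutions has a basis with $r$ distinct orders of vanishing at the point. These integers are the roots of the indicial polynomial, and so its constant term is an integer. Since $l\,a_l$ divides $(2l)!$, either $(2l)!\,t^l$ or $(2l)!\,t^l(2t-1)$ is an integer.

A prime $k$ divides $(2l)!$ fewer than $2l/(k-1)$ times. Thus an odd prime divides it fewer than $l$ times, and $2$ divides it fewer than $2l$ times. If the denominator of $t$ had an odd prime factor, or the factor $4$, then that prime would remain in the denominator of $(2l)!\,t^l$. It would also divide the denominator of $2t-1$. Neither of our two numbers could then be an integer. We conclude that $2t$ is a positive integer.

\subsubsection*{Step 4: conclusion.}
By Stokes' theorem and the residue theorem,
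\[
A = -4\int_\Omega\partial_{\bar z}p = 2i\int_{\partial\Omega}q\,dz = 4\pi\sum t ,
\]
with the sum running over the zeros of $W$. Since $0<A<4\pi$, there is exactly one zero, and it has $t=1/2$. Thus $A=2\pi$ and $W=H^{l(l+1)/2}$, where $H$ is holomorphic and smooth on $\overline\Omega$ and has a single zero, which is simple and interior. Then $q=-H'/2H$, so that the function
\[
u=H'+2pH
\]
vanishes on $\partial\Omega$. It is nonzero at the zero of $H$, and satisfies
\[
\partial_{\bar z}u=-\tfrac12\eta^2H , \qquad -4\partial_z\partial_{\bar z}u=2\eta^2u .
\]
Hence $u$ is a Dirichlet eigenfunction with eigenvalue $2$. By \eqref{sphereeq} with $l=1$ and $A=2\pi$, this eigenvalue is simple. After multiplying $u$ and $H$ by a constant, we may suppose $u$ is real.

Because $\eta^{-2}\partial_{\bar z}u$ is holomorphic, the spherical gradient of $u$ is a conformal vector field. So the Hessian of $u$ is a multiple of the metric, and the eigenvalue equation shows the multiple is $-u$. In particular the Hessian vanishes on the boundary. Its tangential component there equals, up to sign, the geodesic curvature times $\partial u/\partial n$, and $\partial u/\partial n\neq 0$ since $H\neq 0$ on the boundary. Therefore $\partial\Omega$ is a great circle. The proof of Theorem~\ref{sphere} is complete.

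\subsection*{How does the argument differ from that of Tang and Wang?}
The ladder in \cite{TW26} is infinite, because a Helmholtz solution in the plane has no last derivative. Tang and Wang follow the monodromy along an expanding family of domains, and show that each Dirichlet eigenvalue forces an eigenphase to complete a turn. The link between eigenphases and eigenvalues is made by approximating solutions with Herglotz waves, and the infinitely many remaining phases make their inequality strict.

At the energies $l(l+1)$ on the sphere, the ladder stops. The solutions that fit on it are not dense among all solutions, and so we do not use approximation. Instead, identity \eqref{master} shows that the discrepancy has a sign. In return, the remainder is a finite sum $\alpha_1+\dots+\alpha_r$, and it can vanish. That is why there is an extremal domain.

\section{\bf Proofs of other results} \label{others}

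\subsection*{Proof of Theorem~\ref{general}(ii)}
Suppose $\lambda_n<\Lambda$. Then $R[u]<\Lambda$ for all nonzero $u$ in some $n$-dimensional subspace of $C_c^\infty(\Omega)$. Since $\Omega$ is conformally equivalent to the disk or the plane, the supports lie in a smooth simply connected subdomain of area $A'<A$. Applying \eqref{dir} on that subdomain gives $n\leq(\Lambda-B)A'/4\pi<(\Lambda-B)A/4\pi$. This proves the Dirichlet statement.

Now suppose $\Omega$ is Lipschitz and $n\leq(\Lambda+B)A/4\pi$. We use the standard fact that $\Omega$ can be approximated from outside by smooth simply connected domains $\Omega_i\supset\overline\Omega$, whose boundaries are graphs in fixed coordinate charts with uniformly bounded Lipschitz constants, and whose areas tend to $A$; see \cite[Theorem~1.12]{V84}. The imbeddings $H^1(\Omega_i)\subset L^4(\Omega_i)$ are then uniformly bounded.

Each $\Omega_i$ has area greater than $A$, and so by \eqref{rob} it has at least $n+1$ Neumann eigenvalues below $\Lambda$. Take $u$ in the span of the corresponding eigenfunctions, with $\int_{\Omega_i}|u|^2\eta^2=1$. Such functions are uniformly bounded in $H^1$, hence in $L^4$, and so their mass on $\Omega_i\setminus\Omega$ tends to $0$ uniformly. Restricting them to $\Omega$ gives $\mu_{n+1}\leq\Lambda/(1-o(1))$. Let $i\to\infty$.

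\subsection*{Proof of Corollary~\ref{hemisphere}}
Here $n=l(l+1)A/4\pi$, and so the inequalities follow from Theorem~\ref{general}(ii). The hemisphere attains them, by Appendix~\ref{app}. If a smooth domain has $\lambda_n=l(l+1)$, then at least $n$ Dirichlet eigenvalues are less than or equal to $l(l+1)$. If it has $\mu_{n+1}=l(l+1)$, then at most $n$ Neumann eigenvalues are less than $l(l+1)$. Either way equality holds in \eqref{sphereeq}, and the domain is a hemisphere.

\subsection*{Proof of Corollary~\ref{plane}}
Take $K=0$. The magnetic eigenvalues converge to the nonmagnetic ones as $B\to 0$, since $B\omega\to 0$ uniformly on $\Omega$.

Choose $B=2\pi n/lA$. Theorem~\ref{general}(ii) says the $n$th magnetic Dirichlet eigenvalue is at least $(2l+1)B$, which tends to $4\pi n/A$ as $l\to\infty$.

For the Robin statement, fix $\e>0$ and define $B>0$ by
\[
(l+1)BA=2\pi(n+\e)+\sigma L .
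\]
The right side of \eqref{rob} equals $n+\e$, and so the $(n+1)$st magnetic Robin eigenvalue is less than $(2l+1)B$. Let $l\to\infty$, and then $\e\to 0$.

\subsection*{An annulus that violates the magnetic bound}
Use ordinary polar coordinates in the plane, fix $B>0$ and $n\geq 3$, and let $\xi=Br^2/2$. For $m\geq 0$ the function
\[
r^me^{im\theta}e^{-\xi/2}(m+1-\xi)
\]
solves the magnetic eigenvalue equation with eigenvalue $3B$. So on the disk $\{\xi<n\}$, the lowest Dirichlet eigenvalue with angular momentum $m$ equals $3B$ when $m=n-1$. It is less than $3B$ when $0\leq m\leq n-2$, by strict domain monotonicity.

Pass to the annulus $\{\e<\xi<n+\e\}$, which has the same area $A=2\pi n/B$. Enlarging the disk lowers the eigenvalue with $m=n-1$ by at least $c\,\e$ for some $c>0$, by Hadamard's formula. Cutting off its eigenfunction near the hole raises the Rayleigh quotient by only $O(\e^{n-1})$, because that function vanishes to order $n-1$ at the origin. The eigenvalues with smaller $m$ change by $o(1)$, since a point has zero capacity. Thus $\lambda_n<3B$ for small $\e$. The conclusion of Theorem~\ref{general}(ii) with $l=1$ therefore fails for this annulus.

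\section{\bf Literature on extremal low eigenvalues under area normalization} \label{literature}

\subsection*{Dirichlet eigenvalues}
Geodesic caps minimize $\lambda_1$ among all spherical domains of given area, by work of Sperner \cite{S73} and Friedland and Hayman \cite{FH76}. This contains the case $l=1$ of the Dirichlet statement in Corollary~\ref{hemisphere}. In the plane, one disk minimizes $\lambda_1$ and two equal disks minimize $\lambda_2$; see \cite{He06}. Berger \cite{B15} proved that the disk is not even a local minimizer of $\lambda_n$ for any $n$ other than $1$ and $3$. Corollary~\ref{hemisphere} shows that the hemisphere behaves quite differently.

\subsection*{Neumann eigenvalues}
Bandle \cite{B72} proved that caps maximize $\mu_2$ among simply connected spherical domains of area at most $2\pi$, which contains the case $l=1$ of the Neumann statement. Provenzano and Savo \cite{PS26} recently removed the restriction on the area. The next eigenvalue $\mu_3$ is maximized by a pair of disjoint equal disks. This was shown for simply connected plane domains by Girouard, Nadirashvili and Polterovich \cite{GNP09}, for all Euclidean domains by Bucur and Henrot \cite{BH19}, and on the sphere by Bucur, Martinet and Nahon \cite{BMN}.

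\subsection*{Closed surfaces}
Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP21} found the supremum of every eigenvalue among metrics of given area on the sphere. Beyond the first positive eigenvalue, the maximizing sequences degenerate into touching round spheres.

\appendix

\section{\bf Eigenvalues of the hemisphere} \label{app}

The spherical harmonics of degree $k$ have eigenvalue $k(k+1)$. Among them, a space of dimension $k$ is odd across the equator and a space of dimension $k+1$ is even. These give the Dirichlet and Neumann eigenfunctions of the hemisphere, respectively. Hence
\[
\#\{ j : \lambda_j\leq l(l+1) \} = \sum_{k=1}^l k = \frac{l(l+1)}{2} = \sum_{k=0}^{l-1}(k+1) = \#\{ j : \mu_j<l(l+1) \} .
\]
In particular, $\lambda_n=\mu_{n+1}=l(l+1)$ when $n=l(l+1)/2$.

\begin{thebibliography}{99}

\bibitem{APS75} M. F. Atiyah, V. K. Patodi and I. M. Singer. Spectral asymmetry and Riemannian geometry I. \emph{Math. Proc. Cambridge Philos. Soc.} 77 (1975), 43--69.

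\bibitem{B72} C. Bandle. Isoperimetric inequality for some eigenvalues of an inhomogeneous, free membrane. \emph{SIAM J. Appl. Math.} 22 (1972), 142--147.

\bibitem{BR80} K. W. Bauer and S. Ruscheweyh. \emph{Differential Operators for Partial Differential Equations and Function Theoretic Applications.} Lecture Notes in Math. 791, Springer, 1980.

\bibitem{BB80} P. B\'erard and G. Besson. Spectres et groupes cristallographiques II: domaines sph\'eriques. \emph{Ann. Inst. Fourier} 30 (1980), 237--248.

\bibitem{B15} A. Berger. The eigenvalues of the Laplacian with Dirichlet boundary condition in $\R^2$ are almost never minimized by disks. \emph{Ann. Global Anal. Geom.} 47 (2015), 285--304.

\bibitem{BH19} D. Bucur and A. Henrot. Maximization of the second non-trivial Neumann eigenvalue. \emph{Acta Math.} 222 (2019), 337--361.

\bibitem{BMN} D. Bucur, E. Martinet and M. Nahon. Sharp inequalities for Neumann eigenvalues on the sphere. arXiv:2208.11413.

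\bibitem{C67} E. Calabi. Minimal immersions of surfaces in Euclidean spheres. \emph{J. Differential Geom.} 1 (1967), 111--125.

\bibitem{EM08} N. Ejiri and M. Micallef. Comparison between second variation of area and second variation of energy of a minimal surface. \emph{Adv. Calc. Var.} 1 (2008), 223--239.

\bibitem{FLPS23} N. Filonov, M. Levitin, I. Polterovich and D. A. Sher. P\'olya's conjecture for Euclidean balls. \emph{Invent. Math.} 234 (2023), 129--169.

\bibitem{FFGKS} S. Fournais, R. L. Frank, M. Goffeng, A. Kachmar and M. Sundqvist. Counting negative eigenvalues for the magnetic Pauli operator. arXiv:2307.16079.

\bibitem{FLW09} R. L. Frank, M. Loss and T. Weidl. P\'olya's conjecture in the presence of a constant magnetic field. \emph{J. Eur. Math. Soc.} 11 (2009), 1365--1383.

\bibitem{FH76} S. Friedland and W. K. Hayman. Eigenvalue inequalities for the Dirichlet problem on spheres and the growth of subharmonic functions. \emph{Comment. Math. Helv.} 51 (1976), 133--161.

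\bibitem{GNP09} A. Girouard, N. Nadirashvili and I. Polterovich. Maximization of the second positive Neumann eigenvalue for planar domains. \emph{J. Differential Geom.} 83 (2009), 637--661.

\bibitem{He06} A. Henrot. \emph{Extremum Problems for Eigenvalues of Elliptic Operators.} Birkh\"auser, 2006.

\bibitem{HPS74} J. Hersch, L. E. Payne and M. M. Schiffer. Some inequalities for Stekloff eigenvalues. \emph{Arch. Rational Mech. Anal.} 57 (1974), 99--114.

\bibitem{KNPP21} M. Karpukhin, N. Nadirashvili, A. V. Penskoi and I. Polterovich. An isoperimetric inequality for Laplace eigenvalues on the sphere. \emph{J. Differential Geom.} 118 (2021), 313--333.

\bibitem{K66} R. Kellner. On a theorem of Polya. \emph{Amer. Math. Monthly} 73 (1966), 856--858.

\bibitem{LS11} R. S. Laugesen and B. A. Siudeja. Sums of Laplace eigenvalues --- rotationally symmetric maximizers in the plane. \emph{J. Funct. Anal.} 260 (2011), 1795--1823. arXiv:1009.5326.

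\bibitem{LS14} R. S. Laugesen and B. A. Siudeja. Sharp spectral bounds on starlike domains. \emph{J. Spectr. Theory} 4 (2014), 309--347.

\bibitem{P61} G. P\'olya. On the eigenvalues of vibrating membranes. \emph{Proc. London Math. Soc.} (3) 11 (1961), 419--433.

\bibitem{PS26} L. Provenzano and A. Savo. On the isoperimetric inequality for the first positive Neumann eigenvalue on the sphere. arXiv:2603.04236.

\bibitem{S73} E. Sperner, Jr. Zur Symmetrisierung von Funktionen auf Sph\"aren. \emph{Math. Z.} 134 (1973), 317--327.

\bibitem{TW26} Q. Tang and Z. Wang. Strict Dirichlet P\'olya inequality for simply connected planar domains. arXiv:2610.13139.

\bibitem{V84} G. Verchota. Layer potentials and regularity for the Dirichlet problem for Laplace's equation in Lipschitz domains. \emph{J. Funct. Anal.} 59 (1984), 572--611.

\end{thebibliography}

\end{document}
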